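# Local maxima of mixed spherical spin glasses: When the Kac–Rice count is typical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the local maxima of a spherical mixed $p$-spin Hamiltonian that have a prescribed energy and radial derivative. The Kac–Rice formula gives their expected number, but rare landscapes can dominate this expectation. For every finite mixture without external field, we determine exactly when it describes the typical landscape on the exponential scale: this happens if and only if an explicit function of one variable is non-positive. When the condition fails, the typical count is exponentially smaller, and the same is true for saddles. We treat a planted critical point as the signal of a Bayesian estimation problem, and compute its free energy by a second-moment argument conditional on the iterates of an Approximate Message Passing algorithm.

## 1 Introduction

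Let $H$ be an isotropic Gaussian polynomial on the unit sphere of $\mathbb R^N$. Such functions are the Hamiltonians of spherical spin glasses, and they serve as standard models of rugged landscapes in physics, statistics and optimization. A basic question is how many local maxima $H$ has at each height, and how stable they are.

The *expected* number of critical points is known on the exponential scale [Fyo04, ABC13, AB13]. Its exponent is called the annealed complexity. For homogeneous polynomials, or pure models, Subag [Sub17] proved that it is also the typical, or quenched, exponent between the threshold and ground state energies. Extensions appear in [AG20, SZ21].

Mixed models behave differently. Auffinger and Ben Arous [AB13] found mixtures whose expected count is exponentially large at energies that are typically not attained. This raised the problem of deciding when the annealed complexity is the typical one. The positive results closest to ours are the following; see [Sub26] for a recent survey.

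- Ben Arous, Subag and Zeitouni [BSZ20] matched the first two moments for nearly pure mixtures, near the ground state.
- Belius and Schmidt [BS22] matched them for all mixtures when the radial derivative is prescribed but the energy is left free.
- Huang and Sellke [HS23] used a truncated second moment to treat the ground state of models with one step of replica symmetry breaking.

In physics, the problem has been studied by the non-rigorous replicated Kac–Rice method [RBBC19, KK23, KD23].

We solve this problem for local maxima. Our criterion is necessary and sufficient, and it covers every finite mixture, every energy and every radial derivative.

The proof adapts the method that Li, Fan, Sen and Wu [LFSW22] used for Bayesian linear regression, following [Bol18, DS19, FW21]. They start an Approximate Message Passing (AMP) algorithm from the signal, condition on its iterates, and compare two conditional moments of the partition function. In our setting the signal is a critical point, and the observation is a noisy copy of the landscape. As in random constraint satisfaction [AC08, CKPZ18], the expected count is typical precisely when the observation cannot be distinguished from an unplanted landscape at an exponential rate.

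A sharp criterion requires the free energy of this planted model at all parameter values, whereas [LFSW22] works at high temperature. We therefore make two changes. We take the conditional first moment around the barycenter of many posterior samples, in the spirit of [Sub24]. We then show that conditioning on the AMP iterates leaves a smaller model of the same type. The first-moment bound for that smaller model supplies the truncation needed for the second moment.

### 1.1 Model and assumptions

Let $S$ be the unit sphere of $\mathbb R^N$, with uniform probability measure $\sigma$. For independent tensors $G_p$ with i.i.d. $N(0,1)$ entries, set
$$H(x)=\frac1{\sqrt N}\sum_{p=2}^P c_p\langle G_p,x^{\otimes p}\rangle,\qquad \xi(t)=\sum_{p=2}^Pc_p^2t^p .$$
Then $N\,\mathbb E H(u)H(v)=\xi(u\cdot v)$.

**Assumption 1.1 (Mixture).** At least two of the coefficients $c_p$ are non-zero.

Let $\mathrm{Crt}_\delta(E,\mu)$ be the number of critical points $x$ of $H|_S$ with
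$$|H(x)-E|\le\delta,\qquad |x\cdot\nabla H(x)-\mu|\le\delta .$$
Let $\mathrm{Max}_\delta(E,\mu)$ be the number of local maxima among them.

Put $\mu_c=2\sqrt{\xi''(1)}$. Let $\Phi(\mu)$ be the integral of $\log|\mu-\cdot|$ against the semicircle law on $[-\mu_c,\mu_c]$. By Assumption 1.1, there are unique $\beta,r\in\mathbb R$ for which
$$\nu(t)=\beta\xi(t)+rt\xi'(t),\qquad \kappa(t)=\beta\nu(t)+rt\nu'(t)\tag{1}$$
satisfy $\nu(1)=E$ and $\nu'(1)=\mu$. The annealed complexity is
$$\Sigma(E,\mu)=\tfrac12-\tfrac12\log\xi'(1)+\Phi(\mu)-\tfrac12\kappa(1).$$
It is the limit of $N^{-1}\log\mathbb E\,\mathrm{Crt}_\delta$ as $N\to\infty$ and then $\delta\to0$. The same limit holds for $\mathrm{Max}_\delta$ when $\mu\ge\mu_c$. If $\mu<\mu_c$ or $\Sigma<0$, then $\mathrm{Max}_\delta=0$ with high probability for small $\delta$ [AB13, BSZ20].

### 1.2 Planted model and replica-symmetric potential

**Definition 1.2.** A *model* consists of a number $\epsilon>0$ and centered, jointly Gaussian polynomials $K,H$ such that
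$$N\,\mathbb E K(u)K(v)=\kappa(u\cdot v),\quad N\,\mathbb E K(u)H(v)=\nu(u\cdot v),\quad N\,\mathbb E H(u)H(v)=\xi(u\cdot v).$$
Here $\kappa,\nu,\xi$ are fixed polynomials without constant or linear terms. The model is *radial* if $K(u)=\beta H(u)+r\,u\cdot\nabla H(u)$, in which case (1) holds.

Write $\nabla^\perp$ for the gradient tangent to the sphere, and define
$$\Theta(x)=K(x)-\frac{|\nabla^\perp H(x)|^2}{2\epsilon},\qquad Z=\int_S e^{N\Theta}\,d\sigma,\qquad F_N=\frac1N\log\frac{Z}{\mathbb E Z}.$$
With $\Gamma=\xi'(1)+\epsilon$, we have $\mathbb EZ=e^{N\kappa(1)/2}(\epsilon/\Gamma)^{(N-1)/2}$.

The *planted law* $\mathbb Q$ of $(x,K,H)$ has density $e^{N\Theta(x)}/\mathbb EZ$ with respect to $\sigma\otimes\mathbb P$. Thus $e^{NF_N}$ is the likelihood ratio between the planted and unplanted landscapes.

For $t\in[0,1)$, set $\Delta(t)=\Gamma-\xi'(t)$ and $\omega(t)=\Delta(t)/(1-t)$. The potential of the model is
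$$\phi(t)=\frac12\left[\kappa(t)-\frac{\nu'(t)^2}{\xi''(t)+\omega(t)}-\log\frac{\omega(t)}{\Gamma}+t-\frac{\xi'(t)}{\Gamma}\right].\tag{2}$$
We write $\phi_{E,\mu}$ for the function (2) with $\nu,\kappa$ given by (1) and $\epsilon=0$. In that case $\omega$ is a polynomial, so $\phi_{E,\mu}$ extends continuously to $[0,1]$.

### 1.3 Main results

Our first result is the criterion.

**Theorem 1.3 (Typical counts).** Suppose Assumption 1.1 holds.

(a) Let $\mu\ge\mu_c$ and $\Sigma(E,\mu)\ge0$. If $\phi_{E,\mu}\le0$ on $[0,1]$, then for all $\delta,s>0$,
$$\lim_{N\to\infty}\mathbb P\left(\mathrm{Max}_\delta(E,\mu)\ge e^{N(\Sigma(E,\mu)-s)}\right)=1 .$$

(b) Let $E,\mu$ be arbitrary. If $\phi_{E,\mu}(t)>0$ for some $t\in[0,1]$, then there are $c,\delta>0$ such that, for all large $N$,
$$\mathbb P\left(\mathrm{Crt}_\delta(E,\mu)\ge e^{N(\Sigma(E,\mu)-c)}\right)\le e^{-cN}.$$

Markov's inequality gives the upper bound that matches (a). Next, we describe the set $\mathcal R$ of pairs $(E,\mu)$ that satisfy the hypotheses of (a).

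**Theorem 1.4 (The typical region).** Under Assumption 1.1, $\mathcal R$ is convex and has non-empty interior. The total number $\mathrm{Max}$ of local maxima satisfies, in probability,
$$\frac1N\log \mathrm{Max}\to\frac12\log\frac{\xi''(1)}{\xi'(1)}-\frac{\xi''(1)-\xi'(1)}{\xi''(1)+\xi'(1)} .$$

The last statement is a high-probability counterpart of the moment computation in [BS22], which concerns the line $\beta=0$. Both theorems rest on the following formula.

**Theorem 1.5 (Planted free energy).** For every radial model,
$$\lim_{N\to\infty}\mathbb E_{\mathbb Q}F_N=\max_{t\in[0,1)}\phi(t).$$

**Remark 1.6.** Case (b) does occur for local maxima with $\Sigma>0$. Take $\xi(t)=t^2+t^p$ with $p$ large, and $(E,\mu)=(4,3p+2)$. Then $\mu>\mu_c$, $\nu=t^2+3t^p$ and $\kappa=t^2+9t^p$. Hence $\Sigma=\frac12\log p+O(1)$, while $\phi_{E,\mu}(0)=\phi'_{E,\mu}(0)=0$ and $\phi''_{E,\mu}(0)=\frac12+O(1/p)$.

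**Remark 1.7.** We do not prove the analogue of (a) for saddles of extensive index. We also do not compute the quenched complexity in case (b), for which [KK23] gives a prediction.

### Notation

Bold letters denote pairs $\mathbf u=(u,\hat u)\in\mathbb R^{N\times2}$. The standard basis of $\mathbb R^2$ is $e_1,e_2$, and $\langle\cdot,\cdot\rangle$ is the Euclidean or Frobenius inner product. "With high probability" means with probability tending to one. A random $o(1)$ tends to zero in probability.

We regard $(K,H)$ as a linear function of a vector $G\sim N(0,I/N)$. We write $\|H\|$ for the $C^3$ norm on a ball of large fixed radius. Changing $G$ by $v$ changes $H$ by at most $C|v|$ in this norm. A standard net argument gives $\mathbb P(\|K\|+\|H\|>s)\le e^{-cNs^2}$ for $s\ge C_0$.

## 2 AMP for the planted critical point

Fix a model. Because $\Theta$ involves a gradient, we work with pairs, as the replica computation of [KK23] does. Define
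$$\mathcal L(\mathbf u)=K(u)+\hat u\cdot\nabla H(u).$$
Differentiating the covariances gives $N\,\mathbb E\mathcal L(\mathbf u)H(v)=\psi(\mathbf u^\top v)$ and $N\,\mathbb E\mathcal L(\mathbf u)\mathcal L(\mathbf v)=\Xi(\mathbf u^\top\mathbf v)$, where
$$\psi(a,\hat a)=\nu(a)+\hat a\,\xi'(a),$$
$$\Xi(Q)=\kappa(Q_{11})+(Q_{12}+Q_{21})\nu'(Q_{11})+Q_{12}Q_{21}\xi''(Q_{11})+Q_{22}\xi'(Q_{11}).$$

For positive semidefinite $2\times2$ matrices $Q_0,\dots,Q_k$,
$$\nabla^k\Xi(Q_0)[Q_1,\dots,Q_k]\ge0.\tag{3}$$
By linearity, it suffices to check this for $Q_i=v_iv_i^\top$, $i\ge1$. Choose $\mathbf u$ with Gram matrix $Q_0$, and orthonormal vectors $\tau_i$ orthogonal to $\mathbf u$. The left side is then $N$ times the variance of $\nabla^k\mathcal L(\mathbf u)[\tau_1v_1^\top,\dots,\tau_kv_k^\top]$.

For $t\in[0,1)$, with all functions evaluated at $t$, define
$$R=-\frac{\nu'}{\xi''+\omega},\qquad D=\frac1\Delta-\frac1\Gamma-\frac{R^2}{1-t},\qquad M=\begin{pmatrix}t&R\\R&D\end{pmatrix},$$
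$$X=\operatorname{diag}(1,-1/\Gamma),\qquad Y=X-M,\qquad A=\nabla\Xi(M),\qquad \Lambda=\Xi(M)+\langle A,Y\rangle .$$
Note that $Ae_2=\nabla\psi(t,R)$. The next result, proved in Appendix A, rewrites $\phi'(t)=0$ as a matrix fixed point equation.

**Proposition 2.1.** We have $\det Y=-1/\omega$ and
$$A-Y^{-1}+X^{-1}=2\phi'(t)\,e_1e_1^\top.\tag{4}$$
If $\phi'(t)=0$, then $M=XAY\succeq0$. If also $\phi''(t)\le0$, then $\frac{d}{dt}M\succeq0$.

We can realize $\mathbb Q$ from an unplanted Hamiltonian $H^0$. Let $x\sim\sigma$, and let $\zeta\sim N(0,I/N)$ on $x^\perp$, both independent of $H^0$. Put $g=\nabla^\perp H^0(x)+\sqrt\epsilon\,\zeta$. The quadratic term of $\Theta$ amounts to conditioning on $g=0$, and the term $K(x)$ shifts the mean. By Gaussian regression, the planted Hamiltonian has the law of
$$H(u)=H^0(u)+\nu(u\cdot x)-\xi'(u\cdot x)\,\frac{u\cdot g}{\Gamma}.\tag{5}$$
The analogous formula holds for $K$. In particular, the tail bound for $\|K\|+\|H\|$ also holds under $\mathbb Q$.

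For a radial model and a critical point $t$ of $\phi$, consider the iteration
$$\mathbf m^0=x\,e_1^\top M,\qquad \mathbf m^{j+1}=(x,g)M+\mathbf z(\mathbf m^j)\,Y .\tag{6}$$
Here $\mathbf z$ is the Onsager-corrected gradient of the function $\mathcal L^0$ built from $H^0$. It is defined in Appendix B, where we prove the following.

**Proposition 2.2.** Consider a radial model and $t\in(0,1)$ with $\phi'(t)=0$ and $\phi''(t)<0$. In probability, as $N\to\infty$ and then $j\to\infty$, the pair $\mathbf m=\mathbf m^j$ satisfies
$$\mathbf m^\top\mathbf m\to M,\qquad \mathcal L(\mathbf m)\to\Lambda,\qquad \nabla H(m)-\mathbf m\left[Y^{-1}e_2+\nabla^2\psi(t,R)\,Ye_1\right]\to0.\tag{7}$$

## 3 Analysis of the planted partition function

Both conditional moments are computed on bands. Let $\phi'(t)=0$, and let $\mathbf m$ have Gram matrix $M$. Set $\rho=-R/(1-t)$ and $a=(1,\rho)^\top$.

For $y$ orthogonal to $\mathbf m$ with $|y|^2=1-t$, the pair $\mathbf u=\mathbf m+ya^\top$ has Gram matrix $\operatorname{diag}(1,\hat D)$, where $\hat D=1/\Delta(t)-1/\Gamma$.

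Let $K_\flat(y)$ and $H_\flat(y)$ be the parts of degree at least two in $y$ of $\mathcal L(\mathbf m+ya^\top)$ and $H(m+y)$. Their covariance functions $\kappa_\flat,\nu_\flat,\xi_\flat$ are the parts of degree at least two in $b$ of
$$\Xi(M+b\,aa^\top),\qquad \psi(t+b,R+\rho b),\qquad \xi(t+b).$$
With the same $\epsilon$, they define a model on the sphere $|y|^2=1-t$, which rescaling turns into a model on a unit sphere. Let $\phi_\flat(b)$ be its potential, as a function of the unscaled overlap $b\in[0,1-t)$. Finally, put
$$\mathcal T(t)=\frac12\left[\kappa_\flat(1-t)+\epsilon\hat D-\kappa(1)-\log\frac{\omega(t)}\Gamma\right].$$

**Lemma 3.1.** If $\phi'(t)=0$, then $\phi_\flat(b)=\phi(t+b)-\phi(t)$ and $\Lambda(t)+\mathcal T(t)=\phi(t)$.

This is proved in Appendix A. The next two lemmas are proved in Appendices C and D.

### 3.1 Conditional first moment

**Lemma 3.2.** For every model, $\limsup_{N\to\infty}\mathbb E_{\mathbb Q}F_N\le\max\phi$.

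### 3.2 Conditional second moment

**Lemma 3.3.** Consider a radial model whose potential has a global maximum at $t\in(0,1)$, with $\phi''(t)<0$. For every $\delta>0$ and all large $N$,
$$\mathbb Q\big(F_N\ge\phi(t)-\delta\big)\ge e^{-\delta N}.$$

### 3.3 Limiting free energy

**Lemma 3.4.** For every model and $s>0$, there is $c>0$ such that $\mathbb Q(|F_N-\mathbb E_{\mathbb Q}F_N|>s)\le e^{-cN}$ for all large $N$.

*Proof.* Given $x$, the vector $G$ is Gaussian with covariance at most $I/N$. By rotational invariance, the conditional law of $F_N$ does not depend on $x$. On the convex set $\{\|K\|+\|H\|\le C_0\}$, the function $F_N$ is Lipschitz in $G$, with a constant independent of $N$. Apply Gaussian concentration to a Lipschitz extension, and use the tail bound outside this set. ∎

*Proof of Theorem 1.5.* The upper bound is Lemma 3.2. The quantity $N\,\mathbb E_{\mathbb Q}F_N$ is a relative entropy, so $\mathbb E_{\mathbb Q}F_N\ge0=\phi(0)$. If $\phi$ has a global maximum at some $t>0$ with $\phi''(t)<0$, the lower bound follows from Lemmas 3.3 and 3.4.

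It remains to remove degenerate maxima. Replace $K$ by $\lambda K$. Then $2\phi=\lambda^2q-h$, where $q=\kappa-\nu'^2/(\xi''+\omega)$ and
$$h'(t)=\frac{t}{1-t}\left(1-\frac{\xi'(t)\,\xi''(t)}{t\,\Gamma\,\omega(t)}\right).$$
This is positive on $(0,1)$, because convexity of $\xi'$ gives
$$\xi'(t)/t<\Gamma,\qquad \xi''(t)<\omega(t).\tag{8}$$
A degenerate critical point in $(0,1)$ therefore makes $\lambda^{-2}$ a critical value of the rational function $q'/h'$. This excludes only finitely many $\lambda$. By (5), $\mathbb E_{\mathbb Q}F_N$ is locally Lipschitz in $\lambda$, uniformly in $N$. Since $\max\phi$ is also continuous in $\lambda$, we may let $\lambda\to1$. ∎

## 4 Proofs of the main results

Fix $(E,\mu)$, and write $\Sigma=\Sigma(E,\mu)$. For $\eta\in(0,1)$, split $H=H_1+H_2$ into independent parts with mixtures $(1-\eta)\xi$ and $\eta\xi$.

In this section, $F_N$ and $\mathbb Q$ refer to the radial model built from $H_1$, with $\beta,r$ as in (1) and $\epsilon=\eta\xi'(1)$. Its value of $\Gamma$ is $\xi'(1)$. Let $\phi^\eta$ be its potential, and let $f_\eta=\max\phi^\eta$. As $\eta\to0$, we have $\phi^\eta\to\phi_{E,\mu}$ locally uniformly on $[0,1)$.

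### 4.1 The Kac–Rice measure

Fix $x\in S$. Let $\mathbb P_{E',\mu'}$ be the law of $(H_1,H_2)$ given $H(x)=E'$ and $\nabla H(x)=\mu'x$. Let $W$ be the restriction of the Euclidean Hessian $\nabla^2H(x)$ to $x^\perp$. It is a GOE matrix independent of the conditioning, and the spherical Hessian is $W-\mu'I$.

We use three standard facts [AGZ10]:

- $\|W\|_{\rm op}\to\mu_c$ in probability.
- For $\mu'>\mu_c$, we have $N^{-1}\log\det(\mu'I-W)\to\Phi(\mu')$ in probability.
- Locally uniformly in $\mu'\in\mathbb R$, we have $\mathbb E\det(\mu'I-W)^2\le e^{2N\Phi(\mu')+o(N)}$.

The last follows from concentration of the Lipschitz linear statistic $\operatorname{Tr}\log((\mu'I-W)^2+s^2)$, on letting $s\to0$.

Let $\mathcal A$ be a rotation-invariant property of $(x,H_1,H_2)$. By the Kac–Rice formula [AW09], the expected number of points counted by $\mathrm{Crt}_\delta$ that satisfy $\mathcal A$ is
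$$\int_{|E'-E|,\,|\mu'-\mu|\le\delta}e^{N[\Sigma(E',\mu')-\Phi(\mu')]+o(N)}\;\mathbb E_{E',\mu'}\big[|\det(\mu'I-W)|\,\mathbf 1_{\mathcal A}\big]\,dE'd\mu'.\tag{9}$$

**Lemma 4.1.** For each $\eta\in(0,1)$ and $s>0$, there are $c,\delta_0>0$ such that, for $|E'-E|,|\mu'-\mu|\le\delta_0$ and all large $N$,
$$\mathbb P_{E',\mu'}(|F_N-f_\eta|>s)\le e^{-cN}.$$

*Proof.* Decompose $H_1$ orthogonally into three parts: the pair $(H_1(x),x\cdot\nabla H_1(x))$, the vector $\nabla^\perp H_1(x)$, and the remainder. These parts are independent under both $\mathbb P_{E',\mu'}$ and $\mathbb Q(\cdot\mid x)$.

The last two parts have the same law under both measures, since $\nabla^\perp H_2(x)\sim N(0,\epsilon I/N)$. The first part is Gaussian with variance $O(1/N)$. Its mean is $(1-\eta)(E',\mu')$ under one measure and $(1-\eta)(E,\mu)$ under the other.

So, for any $s'>0$ and small $\delta_0$, the two laws of $G$ can be coupled within distance $s'$, outside an event of exponentially small probability. Theorem 1.5, Lemma 3.4 and the Lipschitz property of $F_N$ complete the proof. ∎

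### 4.2 Atypical counts

*Proof of Theorem 1.3(b).* Choose $\eta$ with $f_\eta>0$, and let $\mathcal A=\{F_N\le f_\eta/2\}$. Since $\mathbb Ee^{NF_N}=1$, we have $\mathbb P(\mathcal A^c)\le e^{-Nf_\eta/2}$.

Lemma 4.1 gives $\mathbb P_{E',\mu'}(\mathcal A)\le e^{-cN}$ near $(E,\mu)$. Applying Cauchy–Schwarz in (9), and taking $\delta$ small, we get
$$\mathbb E[\mathrm{Crt}_\delta\,\mathbf 1_{\mathcal A}]\le e^{N(\Sigma-c/4)}.$$
Markov's inequality gives the claim, with a smaller $c$. ∎

### 4.3 Typical counts

*Proof of Theorem 1.3(a) for $\mu>\mu_c$.* The constants $c,C$ below depend only on $\xi,E,\mu$.

**Step 1: $f_\eta\to0$ as $\eta\to0$.** Since $\phi_{E,\mu}\le0$, we only need to bound $\phi^\eta(t)$ when $t\to1$ and $\eta\to0$ together. In this limit $\omega\ge\xi''(1)-o(1)$, so
$$\limsup 2\phi^\eta(t)\le\kappa(1)+\log\xi'(1)-\min_{w\ge\xi''(1)}\left[\frac{\mu^2}{\xi''(1)+w}+\log w\right].$$
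Write $\mu=\chi^{-1}+\xi''(1)\chi$ with $0<\chi<\xi''(1)^{-1/2}$. Then $\Phi(\mu)=\frac12\xi''(1)\chi^2-\log\chi$. The minimum is attained at $w=\chi^{-2}$ and equals $1+2\Phi(\mu)$. The right side is therefore $-2\Sigma\le0$.

**Step 2: the likelihood ratio bounds the count.** Let $\delta\le\eta$, with $\eta$ small. Call a point counted by $\mathrm{Crt}_\delta$ *regular* if its matrix $W$ satisfies
$$\|W\|_{\rm op}\le(\mu+\mu_c)/2,\qquad \det(\mu I-W)\le e^{N(\Phi(\mu)+\eta)}.$$
Let $\mathcal N$ be the number of regular points if $\|H\|\le C_0$, and zero otherwise. We claim that, when $\|H_2\|\le C_0\sqrt\eta$,
$$\mathcal N\le\exp\big(N[\Sigma+F_N+C\eta^{1/3}]\big).\tag{10}$$

Near a regular point $x$, put $k(y)=H_1(\sqrt{1-|y|^2}\,x+y)$ for $y\in x^\perp$ with $|y|\le\eta^{1/3}$. On this ball,
$$|\nabla k(0)|\le C\sqrt\eta,\qquad \|\nabla^2k-(W-\mu I)\|_{\rm op}\le C\eta^{1/3}.$$
Thus $k$ is strongly concave and $\nabla k$ is injective. The image of $\nabla k$ contains the ball of radius $c\eta^{1/3}\ge2\sqrt\epsilon$ about the origin. Its Jacobian is at most $e^{N(\Phi(\mu)+C\eta^{1/3})}$.

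On the corresponding cap of $S$, we have $|\nabla^\perp H_1|\le|\nabla k|$. Also $K\ge\kappa(1)-C\eta^{1/3}$ there, because $\beta E+r\mu=\kappa(1)$. Changing variables to $\nabla k$, the cap contributes to $Z$ at least
$$\frac{(2\pi\epsilon/N)^{(N-1)/2}}{2\operatorname{vol}(S)}\;e^{N[\kappa(1)-\Phi(\mu)-C\eta^{1/3}]}.$$
Since $\operatorname{vol}(S)=(2\pi e/N)^{N/2}e^{o(N)}$, this is at least $e^{-N(\Sigma+C\eta^{1/3})}\,\mathbb EZ$.

In the same chart, $H$ is strongly concave on a ball of radius $c$. Regular points are therefore $c$-separated, and their caps are disjoint. This proves (10).

**Step 3: a probability that is not too small.** Put $\iota=f_\eta+C\eta^{1/3}$ with $C$ large. Take $\delta$ small enough for Lemma 4.1 with $s=\eta$.

Under $\mathbb P_{E',\mu'}$, with high probability, $x$ is regular, $\|H\|\le C_0$, $\|H_2\|\le C_0\sqrt\eta$ and $F_N\le f_\eta+\eta$. By (9) and (10),
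$$\mathbb E\big[\mathcal N\,\mathbf 1\{\mathcal N\le e^{N(\Sigma+\iota)}\}\big]\ge e^{N(\Sigma-\iota)}.$$
Hence $\mathbb P\big(\mathcal N\ge\frac12e^{N(\Sigma-\iota)}\big)\ge\frac12e^{-2\iota N}$.

**Step 4: high probability.** The last event depends only on the coefficient vector of $H$. By the Gaussian isoperimetric inequality, this vector lies within distance $3\sqrt\iota$ of the event with high probability. So $H$ is within $C\sqrt\iota$, in the norm $\|\cdot\|$, of a Hamiltonian for which $\mathcal N\ge\frac12e^{N(\Sigma-\iota)}$.

By strong concavity, each regular point of that Hamiltonian lies within $C\sqrt\iota$ of a local maximum of $H$. These maxima are distinct. Their energies and radial derivatives are within $\delta+C\sqrt\iota$ of $(E,\mu)$. By Step 1, $\iota\to0$ as $\eta\to0$, which proves the claim. ∎

### 4.4 The typical region and marginal maxima

*Proof of Theorem 1.4, and of Theorem 1.3(a) for $\mu=\mu_c$.* Cauchy–Schwarz over the degrees $p$ gives $\nu'^2\le\kappa\,(\xi''+\xi'/t)$, and $\xi'/t\le\omega$. Hence $\kappa-\nu'^2/(\xi''+\omega)$ is a non-negative quadratic form in $(\beta,r)$. So $\phi_{E,\mu}(t)$ is convex in $(E,\mu)$. Since $\Sigma$ is concave on $\{\mu\ge\mu_c\}$, the set $\mathcal R$ is convex.

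Let $(E_*,\mu_c)$ be the point of the line $\mu=\mu_c$ at which $\beta=0$. There $\kappa(1)=4\xi''(1)/(\xi'(1)+\xi''(1))$. So $\Sigma(E_*,\mu_c)$ equals the constant in Theorem 1.4, which is positive because $\xi''(1)>\xi'(1)$.

Lemma E.1 gives $\phi_{E_*,\mu_c}(t)\le-ct^2$. A change of size $s$ in $(E,\mu)$ changes $\phi_{E,\mu}(t)$ by $O(st^2)$. Thus $\mathcal R$ contains a neighborhood of $(E_*,\mu_c)$ in $\{\mu\ge\mu_c\}$.

By convexity, every point of $\mathcal R$ with $\mu=\mu_c$ is a limit of points of $\mathcal R$ with $\mu>\mu_c$. Continuity of $\Sigma$ then extends Theorem 1.3(a) to $\mu=\mu_c$.

Applying this at $(E_*,\mu_c)$ gives the lower bound on $\mathrm{Max}$. The upper bound follows from Markov's inequality, since $N^{-1}\log\mathbb E\,\mathrm{Max}$ converges to the same constant [AB13]. ∎

## Appendix A. Properties of the fixed point equation

*Proof of Proposition 2.1.* The definitions of $R$ and $D$ give $\det Y=-1/\omega$, $A_{12}=\nu'+R\xi''=-R\omega$, $A_{22}=\xi'$ and
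$$Y^{-1}=\begin{pmatrix}\frac{1-R^2\omega}{1-t}&-R\omega\\-R\omega&-\Delta\end{pmatrix}.$$
This proves (4) except in the $(1,1)$ entry. For that entry, write
$$2\phi(t)=\min_{\tilde R}\left\{\kappa+2\tilde R\nu'+\tilde R^2(\xi''+\omega)\right\}-\log\frac\omega\Gamma+t-\frac{\xi'}\Gamma .\tag{11}$$
The minimizer is $R$. Differentiating, with $\omega'=(\omega-\xi'')/(1-t)$, gives $2\phi'=A_{11}+(R^2\omega-t)/(1-t)$, as required.

Now let $\phi'(t)=0$. Then (4) gives $XAY=X-Y=M$. If $t=0$, then $M=0$. Otherwise write $M=M_0+(\det M/t)\,e_2e_2^\top$, where $M_0\succeq0$ has rank one. Then
$$A=\nabla\Xi(M_0)+\xi''\,(\det M/t)\,e_1e_1^\top,$$
and $\nabla\Xi(M_0)\succeq0$ by (3). Therefore
$$\Gamma\omega\det M=\det A\ge(\xi'\xi''/t)\det M.$$
By (8), $\det M\ge0$, and so $M\succeq0$.

Finally, put $\dot M=\frac d{dt}M$. Differentiating (4) gives
$$Y^{-1}\dot MY^{-1}=\nabla^2\Xi(M)[\dot M,\cdot]-2\phi''(t)\,e_1e_1^\top.\tag{12}$$
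Since $\dot M_{11}=1$, we may write $\dot M=M_1+(\det\dot M)\,e_2e_2^\top$ with $M_1\succeq0$.

If $\phi''(t)\le0$, then by (3) the right side of (12) is a positive semidefinite matrix plus $\xi''(\det\dot M)\,e_1e_1^\top$. Its $(2,2)$ entry is $\xi''$. Taking determinants gives $\omega^2\det\dot M\ge\xi''^2\det\dot M$. By (8), $\dot M\succeq0$. ∎

*Proof of Lemma 3.1.* Undoing the rescaling, and using $\xi_\flat'(1-t)+\epsilon=\Delta(t)$,
$$2\phi_\flat(b)=\kappa_\flat(b)-\frac{\nu_\flat'(b)^2}{(\xi''+\omega)(t+b)}-\log\frac{\omega(t+b)}{\omega(t)}+\frac b{1-t}-\frac{\xi_\flat'(b)}{\Delta(t)}.$$
Since $A_{12}=\rho\Delta(t)$, we have
$$\nu_\flat'(b)=\nu'(t+b)+(R+\rho b)\xi''(t+b)-\rho\Delta(t+b).$$

In (11) at $t+b$, substitute $\tilde R=R+\rho b+z$, noting that $R+\rho b=-\rho(1-t-b)$. The coefficient of $z$ is then $2\nu_\flat'(b)$. Up to an affine function of $b$, the terms free of $z$ add up to
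$$\Xi(M+b\,aa^\top)-\frac{\xi'(t+b)}{\Delta(t)}-\log\omega(t+b).$$
Thus $\phi(t+b)-\phi_\flat(b)$ is affine in $b$. Since $\phi_\flat(0)=\phi_\flat'(0)=\phi'(t)=0$, it equals $\phi(t)$.

For the second identity, use
$$M+(1-t)aa^\top=\operatorname{diag}(1,\hat D),\qquad (1-t)aa^\top=Y+e_2e_2^\top/\Delta,\qquad \Gamma\hat D=\xi'(t)/\Delta .$$
These give $\kappa_\flat(1-t)+\epsilon\hat D-\kappa(1)=-\Lambda$. Hence $\Lambda+\mathcal T=\frac12[\Lambda-\log(\omega/\Gamma)]$.

Moreover $\langle A,Y\rangle=\operatorname{Tr}(X^{-1}M)=t-\Gamma D$, so
$$\Lambda=\kappa+2R\nu'+R^2(\xi''+\omega)+t-\xi'/\Gamma.$$
Comparison with (11) completes the proof. ∎

## Appendix B. State evolution of AMP

We use the linear case of [EMS21, Proposition 3.1]. Start with finitely many vectors that are independent of $H^0$ and have a convergent Gram matrix. By rotational invariance, they may be represented as coordinatewise functions of one i.i.d. vector.

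Suppose each new vector $u$ is a fixed linear combination of the initial vectors, plus a sum $\sum_id_i\,z(u^i)$ over earlier vectors $u^i$. Let $q_i$ be the limit of $u\cdot u^i$, and define
$$z(u)=\nabla H^0(u)-\sum_id_i\,\xi''(q_i)\,u^i.\tag{13}$$
The result states that all these inner products converge in probability. Each $z(u)$ is asymptotically orthogonal to the initial vectors, and $z(u)\cdot z(v)=\xi'(u\cdot v)+o(1)$.

Applying it to the vector $su$ gives $u\cdot\nabla H^0(su)\to\sum_id_i\frac{d}{ds}[s\xi'(sq_i)]$. Both sides are polynomials in $s$ of bounded degree, so we may integrate over $[0,1]$:
$$H^0(u)\to\sum_id_i\,\xi'(q_i).\tag{14}$$

In a radial model, $\mathcal L^0(\mathbf u)=\beta H^0(u)+(ru+\hat u)\cdot\nabla H^0(u)$. Polynomial interpolation writes this as a finite sum $\sum_l\alpha_lH^0(\mathbf uv_l)$, with fixed $\alpha_l\in\mathbb R$ and $v_l\in\mathbb R^2$. We define
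$$\mathbf z(\mathbf u)=\sum_l\alpha_l\,z(\mathbf uv_l)\,v_l^\top.$$
By linearity,
$$\mathbf z(\mathbf u)^\top\mathbf z(\mathbf v)=\nabla\Xi(\mathbf u^\top\mathbf v)+o(1),\qquad \mathbf z(\mathbf u)^\top z(v)=\nabla\psi(\mathbf u^\top v)+o(1).$$
In particular, $\mathbf z(\mathbf u)e_2=z(u)+o(1)$. We take $x$ and $\zeta$ as the initial vectors. Then $g=z(x)+\sqrt\epsilon\,\zeta+o(1)$, so these rules apply to (6).

*Proof of Proposition 2.2.* All identities below hold up to $o(1)$ as $N\to\infty$.

**Overlaps.** By (6), $x^\top\mathbf m^j=e_1^\top M$. Hence $g^\top\mathbf z(\mathbf m^j)=e_2^\top A$. Since $|g|^2=\Gamma$ and $AY=X^{-1}M$, it follows that $g^\top\mathbf m^j=0$.

By induction, $(\mathbf m^i)^\top\mathbf m^j=Q^{\min(i,j)}$, where
$$Q^0=Me_1e_1^\top M,\qquad Q^{j+1}=MX^{-1}M+Y\nabla\Xi(Q^j)Y=M-Y\big[A-\nabla\Xi(Q^j)\big]Y .$$
The difference $Q^{j+1}-Q^j$ is the limiting Gram matrix of $\mathbf m^{j+1}-\mathbf m^j$, so the sequence is increasing. Also $Q^0\preceq M$, since $M_{11}\le1$. By (3) and induction, $Q^j\preceq M$ for all $j$. Thus $Q^j$ increases to a limit $Q\preceq M$.

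**The limit is $M$.** Put $B=M-Q$ and $B'=A-\nabla\Xi(Q)$. Both are positive semidefinite, and $B=YB'Y$. Pairing (12) with $B$ gives
$$2\phi''(t)B_{11}=\nabla^2\Xi(M)[\dot M,B]-\int_0^1\nabla^2\Xi(Q+sB)[\dot M,B]\,ds .$$
The right side is non-negative, by $\dot M\succeq0$ and (3) with $k=3$. Since $\phi''(t)<0$, we get $B_{11}=0$.

Then $B'_{22}=\xi'(t)-\xi'(Q_{11})=0$, so $B'=c\,e_1e_1^\top$ for some $c\ge0$. Since $B_{11}=c(1-t)^2$, we conclude that $B=0$.

**Energy.** Formula (14) gives
$$\mathcal L^0(\mathbf m^{j})=\langle Y,\nabla\Xi(Q^{j-1})\rangle+(R,D)\cdot\nabla\psi(t,R).$$
Since $g^\top\mathbf m^j=0$, the planted terms in (5) add $\kappa(t)+R\nu'(t)$. As $j\to\infty$, the total tends to $\langle Y,A\rangle+\Xi(M)=\Lambda$.

**Gradient.** By (13),
$$\nabla H^0(m^j)=\mathbf z(\mathbf m^j)e_2+R\,\xi''(t)\,x+\mathbf m^{j-1}\nabla^2\psi(Q^{j-1}e_1)\,Ye_1 .$$
The planted terms add $\nu'(t)x-\xi'(t)g/\Gamma$. Since $MY^{-1}=XA$, equation (6) gives
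$$\mathbf m^{j+1}Y^{-1}e_2=A_{12}\,x-\xi'(t)g/\Gamma+\mathbf z(\mathbf m^j)e_2 .$$
Combining these,
$$\nabla H(m^j)=\mathbf m^{j+1}Y^{-1}e_2+\mathbf m^{j-1}\nabla^2\psi(Q^{j-1}e_1)\,Ye_1.$$
The differences $\mathbf m^{j\pm1}-\mathbf m^j$ vanish as $j\to\infty$, which gives (7). ∎

## Appendix C. Analysis of the conditional first moment

*Proof of Lemma 3.2.* Write $\mathcal L(\mathbf u)=\langle G,\ell_{\mathbf u}\rangle$, so that $\langle\ell_{\mathbf u},\ell_{\mathbf v}\rangle=\Xi(\mathbf u^\top\mathbf v)$. For $x\in S$, put $\hat x=-\nabla^\perp H(x)/\epsilon$ and $\mathbf x=(x,\hat x)$. Then $\nabla_G\Theta(x)=\ell_{\mathbf x}$.

Under $\mathbb Q$, the coordinates of $\nabla^\perp H(x)$ are independent with variance $\xi'(1)\epsilon/(\Gamma N)$. Hence
$$\mathbf x^\top\mathbf x=X+e_2e_2^\top/\epsilon+o(1).$$
Throughout, the tail bound for $\|K\|+\|H\|$ lets us pass from convergence in probability to convergence of expectations.

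**Step 1: pinning the overlaps.** We add weak side information, as in [Eld20]. Reveal $\mathbf s=\lambda\mathbf x+\sqrt{\lambda/N}\,\mathbf b$, where $\mathbf b$ is standard Gaussian. The posterior of $x$ given $(G,\mathbf s)$ has density $e^{N\Theta_{\mathbf s}}/Z_{\mathbf s}$, where
$$\Theta_{\mathbf s}(x)=\Theta(x)+\langle\mathbf s,\mathbf x\rangle-\lambda|\mathbf x|^2/2 .$$

The posterior covariance of $\mathbf x$ satisfies $\frac d{d\lambda}\mathbb E\operatorname{Tr}\mathrm{Cov}=-N\,\mathbb E\|\mathrm{Cov}\|_F^2$ [PP09]. So we can choose $\lambda\in(0,N^{-1/2}]$ with $\mathbb E\|\mathrm{Cov}\|_F^2=O(N^{-1/2})$.

Let $x^1=x$, and let $x^2,x^3,\dots$ be further independent posterior samples. Let $\bar M$ be the Gram matrix of the posterior mean of $\mathbf x$. Then
$$(\mathbf x^i)^\top\mathbf x^j=\bar M+o(1)\qquad(i\ne j).$$
The difference $\Theta_{\mathbf s}-\Theta$ and its gradients in $x$ and $G$ are $o(1)$, uniformly on $S$.

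**Step 2: the overlaps solve the fixed point equation.** Let $\pi$ be the law of $(G,\mathbf s,x^1,\dots,x^n)$. Let $\pi_0$ be the product of $N(0,I/N)$, $N(0,\lambda I/N)$ and $\sigma^{\otimes n}$. Then
$$\frac{d\pi}{d\pi_0}=\frac{\prod_{i\le n}e^{N\Theta_{\mathbf s}(x^i)}}{Z_{\mathbf s}^{\,n-1}\,\mathbb EZ}.\tag{15}$$
For each vector field $v(G,x^1,\dots,x^n)$ used below, integration by parts in $G$ gives
$$\mathbb E\langle G,v\rangle=\mathbb E\Big\langle\sum_{i\le n}\ell_{\mathbf x^i}-(n-1)\ell_{\mathbf x^{n+1}},\,v\Big\rangle+\frac1N\mathbb E\operatorname{div}_Gv+o(1).\tag{16}$$

We may multiply $v$ by any smooth, compactly supported function of $(\mathbf x^1)^\top\mathbf x^2$, since its derivatives contribute only $O(1/N)$. The identities derived next therefore hold almost surely for any subsequential limit in law of $\bar M$. Denote the entries of such a limit by $t,\bar R,\bar D$, and put $\bar A=\nabla\Xi(\bar M)$.

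Take $n=2$. Let $\tau$ be the projection onto $(x^1)^\perp$ of either column of $\mathbf x^2$, and let $v$ represent $\tau\cdot\nabla H(x^1)$. Then
$$\langle G,v\rangle=-\epsilon\,\tau\cdot\hat x^1,\qquad \langle\ell_{\mathbf x^i},v\rangle=\tau^\top\mathbf x^i\,\nabla\psi\big((\mathbf x^i)^\top x^1\big).$$
The term $N^{-1}\operatorname{div}_Gv$ is $0$ for the first column, and $-\xi'(t)/\epsilon+o(1)$ for the second. So (16) yields $-\Gamma\bar Me_2=(X-\bar M)\bar Ae_2$, that is,
$$(1-t)\bar A_{12}=-\bar R\,\Delta(t),\qquad \Delta(t)\bar D=\bar R\,\bar A_{12}+\xi'(t)/\Gamma.\tag{17}$$

Next, take $\tau=x^2-(x^1\cdot x^2)x^1$. As a vector field in $x^1\in S$, it has divergence $-(N-1)\,x^1\cdot x^2$. Integration by parts on the sphere, in which the same test functions may be inserted, gives $\mathbb E\,\partial_\tau\Theta(x^1)=\mathbb E\,t+o(1)$.

The quantity $\partial_\tau\Theta(x^1)$ is the derivative of $\mathcal L$ at $\mathbf x^1$ in the direction $\mathbf d=(\tau,-(\hat x^1\cdot\tau)x^1)$. Let $v$ be the corresponding derivative of $\ell$. Then
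$$\langle v,\ell_{\mathbf x^i}\rangle=\big\langle\nabla\Xi((\mathbf x^1)^\top\mathbf x^i),\,\mathbf d^\top\mathbf x^i\big\rangle .$$
This vanishes for $i=1$, because $\mathbf d^\top\mathbf x^1$ is antisymmetric.

The divergence of $v$ also vanishes. Indeed, the tangential gradient of $H$ is uncorrelated with its tangential second derivatives and with its radial derivative. Finally, the rows of $\mathbf d^\top(\mathbf x^2-\mathbf x^3)$ tend to $(1-t,-\bar R)$ and $(0,0)$. So (16) gives
$$t=(1-t)\bar A_{11}-\bar R\,\bar A_{12}.\tag{18}$$

If $t=1$, then (17) gives $\bar R=0$, which contradicts (18). For $t<1$, (17) says that $\bar M=M(t)$, and then (18) says that $\phi'(t)=0$.

The rational function $\phi'$ tends to $-\infty$ at $1$, so it has finitely many zeros. We conclude that $\bar M=M(t)+o(1)$ for a random critical point $t$ in a fixed finite set.

**Step 3: the energy of the barycenter.** Fix a large $n$, and put $\mathbf m=\frac1n\sum_{i\le n}\mathbf x^i$. Constants in $O(\cdot)$ do not depend on $n$.

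Apply (16) with $v=\ell_{\mathbf m}$. Up to $o(1)$, the inner product on the right side is
$$n\,\Xi\Big(M+\tfrac1n\big(Y+e_2e_2^\top/\epsilon\big)\Big)-(n-1)\,\Xi(M).$$
The divergence term is $-\xi'(t)/\epsilon+O(1/n)+o(1)$. Hence
$$\mathbb E\,\mathcal L(\mathbf m)=\mathbb E\,\Lambda(t)+O(1/n)+o(1).\tag{19}$$

**Step 4: the first moment around the barycenter.** With high probability, $\hat m$ lies in a ball of fixed radius. Let $\mathcal V$ be a $(1/n)$-net of this ball, with $|\mathcal V|\le(Cn)^N$. Let $\mathsf C$ be the Gram matrix of $x^1,\dots,x^n$.

For $\hat v\in\mathcal V$, put
$$U_{\hat v}=\exp\Big(N\Big[\sum_{i\le n}\Theta(x^i)-n\,\mathcal L(m,\hat v)\Big]\Big).$$
Let $I_{\hat v}$ be its integral over $G\sim N(0,I/N)$, with the $x^i$ held fixed.

Under $\pi_0$, the off-diagonal entries of $\mathsf C$ have density $e^{o(N)}(\det\mathsf C)^{(N-n-1)/2}$. Therefore
$$\Upsilon=(\det\mathsf C)^{-(N-n-1)/2}\sum_{\hat v\in\mathcal V}U_{\hat v}/I_{\hat v}$$
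has $\pi_0$-mean at most $(Cn)^Ne^{o(N)}$. By Markov's inequality, $\Upsilon\le(2Cn)^N\,d\pi/d\pi_0$ with high $\pi$-probability. Keep only the point $\hat v$ nearest to $\hat m$, and use (15):
$$\frac{n-1}N\log Z\le n\,\mathcal L(\mathbf m)+\frac n2\log(1-t)+\frac1N\log I_{\hat v}+O(\log n).\tag{20}$$

Let $T$ be the linear map $G\mapsto(\nabla^\perp H(x^i))_{i\le n}$. Evaluating the Gaussian integral,
$$\frac2N\log I_{\hat v}=-\frac1N\log\det\Big(I+\frac{TT^*}\epsilon\Big)+\min_{\hat u^i\perp x^i}\Big\{\Big|\sum_i\ell_{(x^i,\hat u^i)}-n\,\ell_{(m,\hat v)}\Big|^2+\epsilon\sum_i|\hat u^i|^2\Big\}.$$

Up to a matrix of bounded rank and norm, $TT^*$ equals $\xi'(\mathsf C)\otimes I_N$, with $\xi'$ applied entrywise. So the first term is at most $-n\log(\Delta(t)/\epsilon)+o(1)$.

For the minimum, try $\mathbf u^i=\mathbf m+(x^i-m)a^\top$. Up to $o(1)$,
$$(x^i-m)^\top\mathbf m=0,\qquad (x^i-m)\cdot(x^j-m)=(1-t)(\mathbf 1_{i=j}-1/n).$$
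Expanding the square with the kernel $\Xi$ gives
$$\Big|\sum_i\ell_{\mathbf u^i}-n\,\ell_{\mathbf m}\Big|^2=n\,\kappa_\flat(1-t)+O(1),\qquad |\hat u^i|^2=\hat D+O(1/n).$$

We have $\hat u^i\cdot x^i=O(1/n)$ and $|\hat v-\hat m|\le1/n$. So projecting each $\hat u^i$ onto $(x^i)^\perp$, and replacing $\hat m$ by $\hat v$, changes the norm by $O(1)$. The minimum is thus at most $n[\kappa_\flat(1-t)+\epsilon\hat D]+O(\sqrt n)$.

Substituting into (20), we get, with high probability,
$$F_N\le\mathcal L(\mathbf m)+\mathcal T(t)+O(n^{-1/2}).$$
By (19) and Lemma 3.1, $\mathbb E_{\mathbb Q}F_N\le\mathbb E\,\phi(t)+O(n^{-1/2})+o(1)$. Let $N\to\infty$ and then $n\to\infty$. ∎

## Appendix D. Analysis of the conditional second moment

*Proof of Lemma 3.3.* Fix a small $\delta>0$. Constants $C$ may depend on the model, but not on $\delta$.

**Step 1: conditioning.** Run (6) for $j$ steps. Let $V$ be the span of $x$, $g$ and the columns of $\mathbf m^0,\dots,\mathbf m^j$. Decompose $H=H_{\le1}+H_{\ge2}$ orthogonally, according to the degree in the coordinates of $V^\perp$.

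The iterates use only $x$, $\zeta$ and gradients of $H^0$ at adaptively chosen points of $V$. These gradients do not involve $H^0_{\ge2}$. The planted terms in (5) are polynomials on $V$, so $H_{\ge2}=H^0_{\ge2}$.

Let $\mathcal G$ be generated by $x$, $\zeta$, these gradients and $H_{\le1}$. Given $\mathcal G$, the field $H_{\ge2}$ has its unplanted Gaussian law.

Take $j$ large. By Proposition 2.2, with high probability there is a $\mathcal G$-measurable pair $\mathbf m$ such that:

- its columns lie in $V$, and its Gram matrix is exactly $M$;
- the other two statements of (7) hold with error at most $\delta$.

To construct it, replace the positive factor in the polar decomposition of $\mathbf m^j$ by $M^{1/2}$. We may also assume that the $\mathcal G$-measurable quantities $\nabla\mathcal L(\mathbf m)$ and $P_V\nabla^2H(m)$ have norm at most $C$, where $P_V$ is the projection onto $V$.

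**Step 2: the band model has zero free energy.** On the sphere $S_\flat=\{y\in V^\perp:|y|^2=1-t\}$, the fields $K_\flat,H_\flat$ depend only on $H_{\ge2}$. Given $\mathcal G$, they form the band model of Section 3. The loss of a bounded number of dimensions has no effect on the exponential scale.

Let $\Theta_\flat$ and $Z_\flat$ be its exponent and partition function. Let $\mathbb Q_\flat$ be the law of $(y,H_{\ge2})$ obtained by tilting with $e^{N\Theta_\flat(y)}$.

Since $t$ maximizes $\phi$, Lemma 3.1 gives $\max\phi_\flat=0$. By Lemmas 3.2 and 3.4, with high $\mathbb Q_\flat$-probability,
$$Z_\flat\le e^{\delta N}\,\mathbb E[Z_\flat\mid\mathcal G].\tag{21}$$

**Step 3: comparison with the full model.** Put $\mathbf u=\mathbf m+ya^\top$. Under $\mathbb Q_\flat$, the vector $y$ is uniform on $S_\flat$, so the terms linear in $y$ are negligible:
$$\mathcal L(\mathbf u)=\mathcal L(\mathbf m)+K_\flat(y)+o(1),\qquad \nabla H_{\le1}(u)=\nabla H(m)+o(1).$$

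The component of $\nabla H_{\ge2}(u)$ tangent to $S_\flat$ is $\nabla^\perp H_\flat(y)$. The remaining components are boundedly many Gaussians of variance $O(1/N)$, independent of the tangential one. They concentrate at their means.

The tilt shifts the mean of $H_{\ge2}(v)$ by
$$\psi(\mathbf u^\top v)-\psi(\mathbf m^\top v)-(y\cdot v)\,a\cdot\nabla\psi(\mathbf m^\top v).$$
Since $\mathbf u^\top u=e_1$ and $(1-t)a=Ye_1$, the gradient of this function at $v=u$ is
$$\mathbf u\big[\nabla\psi(1,0)-\nabla\psi(t,R)\big]-\mathbf m\,\nabla^2\psi(t,R)\,Ye_1 .$$

The last term cancels against the corresponding term of (7). Also $a^\top Y^{-1}e_2=0$, so (4) gives
$$\mathbf mY^{-1}e_2=\mathbf uY^{-1}e_2=\mathbf u\big[\nabla\psi(t,R)-\Gamma e_2\big].$$
Adding the contributions, with high probability,
$$\nabla H(u)=\nu'(1)\,u-\epsilon\,\hat u+\nabla^\perp H_\flat(y)+O(\delta).$$

The three vectors on the right are orthogonal, and $|\hat u|^2=\hat D$. Since $K(u)=\mathcal L(\mathbf u)-\hat u\cdot\nabla H(u)$, it follows that, with high $\mathbb Q_\flat$-probability,
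$$\Theta(m+y)\ge\Theta_\flat(y)+\Lambda+\epsilon\hat D/2-C\delta.\tag{22}$$

**Step 4: the two moments.** Let $\tilde Z$ be the integral defining $Z_\flat$, restricted to the $y$ for which (21) and (22) hold, and divided by $\mathbb E[Z_\flat\mid\mathcal G]$. Its conditional mean is the $\mathbb Q_\flat$-probability of these two events. So, for large $N$,
$$\mathbb E[\tilde Z\mid\mathcal G]\ge\tfrac12,\qquad \mathbb E[\tilde Z^2\mid\mathcal G]\le e^{\delta N}\,\mathbb E[\tilde Z\mid\mathcal G].$$
By the Paley–Zygmund inequality, $\tilde Z\ge\frac14$ with conditional probability at least $e^{-\delta N}/8$.

Outside an event of probability $e^{-N}$, the function $\Theta$ is $C$-Lipschitz on $S$. Integrating over a $\delta$-neighborhood of $m+S_\flat$ and using (22),
$$Z\ge(1-t)^{N/2}\,e^{N[\Lambda+\epsilon\hat D/2-C\delta]}\;\tilde Z\;\mathbb E[Z_\flat\mid\mathcal G].$$
Here $\mathbb E[Z_\flat\mid\mathcal G]=e^{N\kappa_\flat(1-t)/2+o(N)}(\epsilon/\Delta(t))^{N/2}$.

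Hence, with $\mathbb Q$-probability at least $e^{-2\delta N}$,
$$F_N\ge\Lambda+\mathcal T-C\delta=\phi(t)-C\delta,$$
by Lemma 3.1. Since $\delta$ is arbitrary, the lemma follows. ∎

## Appendix E. An auxiliary inequality

The following plays the role of the second-moment inequality in [BS22].

**Lemma E.1.** Under Assumption 1.1, if $\beta=0$ and $\mu=\mu_c$, then $\phi_{E,\mu}(t)\le-ct^2$ on $[0,1]$ for some $c>0$.

*Proof.* Scale $H$ so that $\xi'(1)=1$, and put $k=\xi''(1)>1$. Then $1-r^2=\big(\frac{k-1}{k+1}\big)^2$.

Write $w=\omega(t)$ and $\alpha=(w-1)/(2w)$. The polynomial $\omega$ has non-negative coefficients, with $\omega(0)=1$, $\omega'(0)>0$ and $\omega(1)=k$. Thus
$$ct\le w-1\le(k-1)t.$$
Also $\xi''(t)\le w$. Moreover $\xi'(t)=1-(1-t)w\ge0$, which gives $t\ge2\alpha$.

Substituting into (2), for $t>0$,
$$2\phi_{E,\mu}(t)=(w-1)\Big[r^2\Big(t-\frac{w-1}{\xi''+w}\Big)+1-t\Big]-\log w\le-(w-1)\Psi,$$
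where
$$\Psi=(1-r^2)(t-\alpha)-d(w),\qquad d(w)=\frac{w+1}{2w}-\frac{\log w}{w-1}.$$
As $t\to0$, we have $\Psi\ge(1-r^2)t/2-O(t^2)$. It therefore suffices to prove $\Psi>0$ on $(0,1]$.

Since $k-1\ge(w-1)/t$,
$$(1-r^2)(t-\alpha)\ge\frac{(w-1)^2(t-\alpha)}{(w-1+2t)^2}.$$
For fixed $w$, the right side is unimodal in $t$. Its minimum over $[2\alpha,1]$ is attained at an endpoint.

At $t=1$ it equals $\frac{(w-1)^2}{2w(w+1)}$. This exceeds $d(w)$, because $\log w>\frac{2(w-1)}{w+1}$.

At $t=2\alpha$ it equals $\frac{w(w-1)}{2(w+2)^2}$. This exceeds $d(w)$ exactly when
$$J(w):=\log w-\frac{w^2-1}{2w}+\frac{w(w-1)^2}{2(w+2)^2}>0.$$
We have $J(1)=0$ and
$$J'(w)=\frac{(w-1)(w-2)(w^2-2w-2)}{w^2(w+2)^3}.$$
The only local minimum of $J$ on $(1,\infty)$ is at $w=1+\sqrt3$. There $J=\log(1+\sqrt3)-1>0$. ∎

## References

[AC08] D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. *FOCS*, 2008.

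[AB13] A. Auffinger and G. Ben Arous. Complexity of random smooth functions on the high-dimensional sphere. *Ann. Probab.* 41, 2013.

[ABC13] A. Auffinger, G. Ben Arous and J. Černý. Random matrices and complexity of spin glasses. *Comm. Pure Appl. Math.* 66, 2013.

[AG20] A. Auffinger and J. Gold. The number of saddles of the spherical $p$-spin model. arXiv:2007.09269.

[AGZ10] G. Anderson, A. Guionnet and O. Zeitouni. *An Introduction to Random Matrices*. Cambridge University Press, 2010.

[AW09] J.-M. Azaïs and M. Wschebor. *Level Sets and Extrema of Random Processes and Fields*. Wiley, 2009.

[Bol18] E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In *Statistical Mechanics of Classical and Disordered Systems*, 2018.

[BS22] D. Belius and M. A. Schmidt. Complexity of local maxima of given radial derivative for mixed $p$-spin Hamiltonians. arXiv preprint, 2022.

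[BSZ20] G. Ben Arous, E. Subag and O. Zeitouni. Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime. *Comm. Pure Appl. Math.* 73, 2020.

[CKPZ18] A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborová. Information-theoretic thresholds from the cavity method. *Adv. Math.* 333, 2018.

[DS19] J. Ding and N. Sun. Capacity lower bound for the Ising perceptron. *STOC*, 2019.

[Eld20] R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. *Probab. Theory Related Fields* 176, 2020.

[EMS21] A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. *Ann. Probab.* 49, 2021. arXiv:2001.00904.

[FW21] Z. Fan and Y. Wu. The replica-symmetric free energy for Ising spin glasses with orthogonally invariant couplings. arXiv:2105.02797.

[Fyo04] Y. V. Fyodorov. Complexity of random energy landscapes, glass transition, and absolute value of the spectral determinant of random matrices. *Phys. Rev. Lett.* 92, 2004.

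[HS23] B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

[KD23] J. Kent-Dobias. When is the average number of saddle points typical? *EPL* 143, 2023.

[KK23] J. Kent-Dobias and J. Kurchan. How to count in hierarchical landscapes: a full solution to mean-field complexity. *Phys. Rev. E* 107, 2023. arXiv:2207.06161.

[LFSW22] Y. Li, Z. Fan, S. Sen and Y. Wu. Random linear estimation with rotationally-invariant designs: Asymptotics at high temperature. arXiv preprint, 2022.

[PP09] M. Payaró and D. P. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inform. Theory* 55, 2009.

[RBBC19] V. Ros, G. Ben Arous, G. Biroli and C. Cammarota. Complex energy landscapes in spiked-tensor and simple glassy models: ruggedness, arrangements of local minima, and phase transitions. *Phys. Rev. X* 9, 2019.

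[Sub17] E. Subag. The complexity of spherical $p$-spin models: a second moment approach. *Ann. Probab.* 45, 2017.

[Sub24] E. Subag. Free energy landscapes in spherical spin glasses. *Duke Math. J.* 173, 2024.

[Sub26] E. Subag. Geometry of spherical spin glasses. arXiv:2601.15966.

[SZ21] E. Subag and O. Zeitouni. Concentration of the complexity of spherical pure $p$-spin models at arbitrary energies. *J. Math. Phys.* 62, 2021.
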